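\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfe{{\mathbf e}}\def\bfh{{\mathbf h}}
\def\bft{{\mathbf t}}\def\bfu{{\mathbf u}}\def\bfx{{\mathbf x}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfsig{{\boldsymbol\sigma}}\def\bfxi{{\boldsymbol\xi}}
\def\calD{{\mathcal D}}\def\calI{{\mathcal I}}\def\calJ{{\mathcal J}}
\def\dbE{{\mathbb E}}\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}
\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\grB{{\mathfrak B}}\def\grE{{\mathfrak E}}\def\grG{{\mathfrak G}}
\def\grJ{{\mathfrak J}}\def\grL{{\mathfrak L}}\def\grM{{\mathfrak M}}
\def\grN{{\mathfrak N}}\def\grS{{\mathfrak S}}\def\grn{{\mathfrak n}}
\def\grt{{\mathfrak t}}\def\gru{{\mathfrak u}}\def\grv{{\mathfrak v}}
\def\alp{{\alpha}}\def\bet{{\beta}}\def\gam{{\gamma}}\def\del{{\delta}}
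\def\eps{\varepsilon}\def\lam{{\lambda}}\def\tet{{\theta}}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Cubic systems beyond the square-root barrier]{Systems of diagonal cubic equations\\ beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula, and hence the Hasse principle, for systems of $r$ diagonal cubic equations in $s\ge(6-\tau)r$ variables whose coefficient matrix has no singular $r\times r$ submatrix. Here $r$ is large and $\tau$ is a positive absolute constant. Square-root cancellation on the minor arcs would require $s>6r$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the system of equations
\begin{equation}\label{1.1}
\sum_{j=1}^s c_{ij}x_j^3=0\quad (1\le i\le r),
\end{equation}
with integral coefficients, and the number $N(P)$ of its integral solutions with $|x_j|\le P$ $(1\le j\le s)$. The matrix $(c_{ij})$ is called {\it highly non-singular} when any $r$ of its columns are linearly independent. For such systems one expects $N(P)$ to be asymptotic to a constant multiple of $P^{s-3r}$. A cubic Weyl sum typically has size $P^{1/2}$, so an argument that estimates the minor arc integrand in absolute value cannot be expected to give an error term below $P^{s/2}$. Such an argument needs $s>6r$. We show that this barrier can be passed by a number of variables proportional to $r$.

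\begin{theorem}\label{theorem1.1}
Put $\tau=10^{-55}$. Suppose that $r\ge 10^{120}$, that $s\ge(6-\tau)r$, and that $(c_{ij})$ is highly non-singular. Then
\[
N(P)=CP^{s-3r}+O\bigl(P^{s-3r-1/(400r^2)}\bigr),
\]
where $C$ is the product of the local densities. One has $C>0$ whenever the system \eqref{1.1} has a non-zero $p$-adic solution for every prime $p$.
\end{theorem}

In particular, these systems satisfy the Hasse principle. We have not tried to optimise the two numerical constants. The theorem says nothing about small values of $r$, such as the case of two equations in twelve variables.

Davenport and Lewis \cite{DL1969} solved the system \eqref{1.1} when $s\ge 27r^2\log 9r$. For highly non-singular systems, Br\"udern and Cook \cite{BC1992} needed only $s>7r$, and Br\"udern and Wooley \cite{BW2002} reduced this to $s\ge 6r+3$. The Hasse principle for $s\ge 6r+1$ is due to Baker \cite{Bak1989} when $r=1$, and to Br\"udern and Wooley when $r=2$ \cite{BW2007} and in general \cite{BW2016}. The last of these papers describes $6r+1$ as the theoretical limit of the circle method. The square-root barrier has been passed for certain cubic problems with special structure. Examples are pairs of forms in eleven variables with a block decomposition \cite{BW2014}, a cubic equation with two linear slices \cite{BW2019}, inhomogeneous Vinogradov systems \cite{Woo2023}, and a cubic fourfold of Perazzo type \cite{BMW2026}. To our knowledge, neither the asymptotic formula nor the Hasse principle was previously known, for any $r$, for all highly non-singular systems in $6r$ variables.

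Two kinds of point on the minor arcs need attention. At points of the first kind, nearly all of the Weyl sums are of about square-root size or smaller, and we must find cancellation among their phases. We do so by complification, the use of Cauchy's inequality to pass to larger systems. Br\"udern and Wooley developed this technique in \cite{BW2016}, and used it with Bessel's inequality to bound non-diagonal contributions in \cite{BW2019, BW2022}. We combine it with the generalised von Neumann inequality \cite{Gow2001, GT2010} and a cubic version of Heath-Brown's square sieve \cite{HB1984}.

At points of the second kind, most of the Weyl sums are appreciably larger. Ordinary mean values cannot show that these points are rare enough, because below the barrier they are dominated by diagonal solutions. We therefore delete the diagonal solutions. What remains is still a count, so its generating function has non-negative Fourier coefficients. By the cancellation already found, this function may be replaced, with negligible error, by a positive measure carried by the large values. For measures that are positive in both senses we prove an inequality with a little room to spare, and iterating it takes us below the barrier.

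In \S2 we evaluate the major arcs and reduce Theorem \ref{theorem1.1} to a minor arc estimate. In \S3 we show that Weyl's inequality is seldom close to being sharp, and we use this in \S4 to study doubly positive measures. A mean value estimate at the barrier is proved in \S5, and the complification argument occupies \S6. These tools are combined in \S7 to control the large values, and the proof is completed in \S8.

Throughout, $P$ is a large integer, as we may clearly assume. Statements involving $\eps$ are asserted for all $\eps>0$. Implicit constants may depend on $\eps$, on the matrix $(c_{ij})$, and on the parameters $l$ and $m$ in \S6. We write $\dbT=\dbR/\dbZ$, $e(\bet)=e^{2\pi i\bet}$ and $x_+=\max\{x,0\}$, and $\|\bet\|$ is the distance from $\bet$ to the nearest integer. The symbol $\oint$ denotes integration over $\dbT^r$.

\section{Generating functions and the major arcs}
We assume the hypotheses of Theorem \ref{theorem1.1} from now on, and put
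\[
\eta=10^{-18},\qquad s_0=\lceil(6-\tau)r\rceil ,
\]
so that $\tau=\eta^3/10$. Define the normalised Weyl sums
\[
f(\bet)=P^{-1}\sum_{1\le x\le P}e(\bet x^3),\qquad g(\bet)=(2P+1)^{-1}\sum_{|x|\le P}e(\bet x^3),
\]
and write
\[
w(\bet)=|f(\bet)|^2+P^{-1}=2P^{-1}+D(\bet),\qquad D(\bet)=P^{-2}\sum_{\substack{1\le x,y\le P\\ x\ne y}}e(\bet(x^3-y^3)).
\]
The {\it level} $z(\bet)\in[0,1]$ is defined by $\max\{|f(\bet)|^2,P^{-1}\}=P^{-z(\bet)}$. Thus
\begin{equation}\label{2.1}
w(\bet)\asymp P^{-z(\bet)},\qquad D(\bet)\ll w(\bet),\qquad g(\bet)\ll P^{-z(\bet)/2}.
\end{equation}
Hua's lemma \cite[Lemma 2.5]{Vau1997} gives
\begin{equation}\label{2.2}
\int_\dbT w(\bet)^2\d\bet\ll P^{\eps-2}.
\end{equation}

Put $\gam_j=\gam_j(\bfalp)=\sum_i c_{ij}\alp_i$, and let $g_j$, $w_j$, $D_j$, $z_j$ denote the values of the corresponding functions at $\gam_j$. Any $r$ of the forms $\gam_j$ define a measure-preserving map from $\dbT^r$ to $\dbT^r$. By orthogonality,
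\begin{equation}\label{2.3}
N(P)=(2P+1)^s\oint g_1\cdots g_s\d\bfalp .
\end{equation}

Let $\grM(X)$ be the set of $\bet\in\dbT$ for which $|q\bet-a|\le XP^{-3}$ for some coprime $a$ and $q$ with $1\le q\le X$. Write
\[
T(a/q)=q^{-1}\sum_{x=1}^qe(ax^3/q),\qquad v(\xi)=\frac12\int_{-1}^1e(\xi t^3)\d t .
\]
If $X\le P^{7/5}$ and $\bet=a/q+\xi P^{-3}$ lies in the arc of $\grM(X)$ about $a/q$, then by \cite[Theorems 4.1 and 4.2]{Vau1997} we have
\begin{equation}\label{2.4}
f(\bet)=T(a/q)\int_0^1e(\xi t^3)\d t+O(X^{1/2}P^{\eps-1}),
\end{equation}
and the main term is $O((q+q|\xi|)^{-1/3})$. The same holds for $g(\bet)$, with main term $T(a/q)v(\xi)$. Weyl's inequality \cite[Lemma 2.4]{Vau1997} shows that
\begin{equation}\label{2.5}
z(\bet)\ge \tfrac12-\eps\quad (\bet\notin\grM(P)).
\end{equation}
Our minor arcs $\grn$ consist of those $\bfalp\in\dbT^r$ for which fewer than $5r$ of $\gam_1,\ldots,\gam_{s_0}$ lie in $\grM(P)$. We also define
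\[
\grS=\sum_{\bfalp\in(\dbQ/\dbZ)^r}\prod_{j=1}^sT(\gam_j(\bfalp)),\qquad \grJ=\int_{\dbR^r}\prod_{j=1}^sv(\gam_j(\bfxi))\d\bfxi .
\]

\begin{lemma}\label{lemma2.1}
Both $\grS$ and $\grJ$ converge absolutely, and
\[
\int_{\dbT^r\setminus\grn}g_1\cdots g_s\d\bfalp=\grS\grJ P^{-3r}+O\bigl(P^{-3r-1/(400r^2)}\bigr).
\]
If \eqref{1.1} has a non-zero $p$-adic solution for every $p$, then $\grS\grJ>0$.
\end{lemma}

\begin{proof}
By \cite[Lemma 4.9]{Vau1997}, the sum of $|T(a/q)|^4$ over the reduced fractions $a/q\in[0,1)$ with $q\le X$ is $O(X^\eps)$. Dyadic summation therefore gives
\begin{equation}\label{2.6}
\sum_{q>X}\sum_{\substack{a=1\\ (a,q)=1}}^q|T(a/q)|^5\ll X^{\eps-1/3},\qquad \int_{|\xi|>X}|v(\xi)|^5\d\xi\ll X^{-2/3}.
\end{equation}
In the same way, we deduce from \eqref{2.4} that for $1\le X\le P$ one has
\begin{equation}\label{2.7}
\int_{\grM(P)}|g|^5\d\bet\ll P^{-3},\qquad \int_{\grM(P)\setminus\grM(X)}|g|^5\d\bet\ll P^{-3}X^{\eps-1/3}.
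\end{equation}

Put $Q=P^{1/(10r)}$ and $R=P^{1/(20r^2)}$. Let $\grN$ be the union of the boxes $|\alp_i-a_i/q|\le QP^{-3}$ $(1\le i\le r)$, with $q\le Q$ and $(q,\bfa)=1$. These boxes are disjoint, and they do not meet $\grn$. If $r$ of the forms $\gam_j$ lie in $\grM(R)$, then on solving for $\bfalp$ we find that $\bfalp\in\grN$. So when $\bfalp\notin\grn\cup\grN$, there are five disjoint groups of $r$ forms lying in $\grM(P)$, and some form of the first group lies outside $\grM(R)$. We apply H\"older's inequality to the five groups and bound the other $g_j$ by $1$. By \eqref{2.7}, these $\bfalp$ contribute $O(P^{-3r}R^{-1/20})$.

The same argument, with \eqref{2.6} in place of \eqref{2.7}, shows that $\grS$ and $\grJ$ converge absolutely. It also shows that truncating them to denominators at most $Q$, and to $\bfxi\in[-Q,Q]^r$, changes them by $O(R^{-1/20})$. The measure of $\grN$ is $O(Q^{2r+1}P^{-3r})$, so by \eqref{2.4} the integral over $\grN$ is $P^{-3r}$ times the product of the truncations, with an error $O(P^{-3r-1/2})$. The asymptotic formula follows.

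A non-zero solution of \eqref{1.1} over $\dbQ_p$ has more than $r$ non-zero coordinates, and is therefore non-singular. Hence the $p$-adic density is positive by Hensel's lemma, and $\grS$ is the absolutely convergent product of these densities. Finally, $\grJ$ is the value at the origin of the continuous density of the vector $(\sum_jc_{ij}t_j^3)_i$, where the $t_j$ are independent and uniform in $[-1,1]$. Each $t_j^3$ has density at least $1/6$ on $(-1,1)$, and $(c_{ij})$ has rank $r$, so $\grJ>0$.
\end{proof}

The rest of the paper is devoted to the estimate
\begin{equation}\label{2.8}
\int_\grn g_1\cdots g_s\d\bfalp\ll P^{-3r-1}.
\end{equation}
Together with \eqref{2.3} and Lemma \ref{lemma2.1}, this gives Theorem \ref{theorem1.1} with $C=2^s\grS\grJ$.

\section{Values close to Weyl's bound}
Let $\grE$ denote the set of $\bet\in\dbT$ with $|f(\bet)|\ge P^{-0.2525}$. We need a better bound for the measure of $\grE$ than Hua's lemma provides. We use Wooley's translation argument \cite{Woo2012}, after splitting the Weyl sum into residue classes modulo a prime. The treatment of the fibres of $\bet\mapsto q\bet$ is akin to steps in \cite{Vau1989} and \cite{CD2026}.

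\begin{lemma}\label{lemma3.1}
One has
\[
\int_{\grE\setminus\grM(P^{7/5})}|f(\bet)|^{12}\d\bet\ll P^{\eps-4.3}.
\]
\end{lemma}

\begin{proof}
Put $Q=P^{3/10}$, $Y=2P/Q$ and $\grB=\grE\setminus\grM(P^{7/5})$. The letters $q$ and $q'$ denote primes in $(Q,2Q]$. Let $\grG_q$ be the set of $\bet\in\dbT$ such that
\begin{equation}\label{3.1}
\|3nq\bet\|>Q^2P^{-2}\log P\quad (1\le n\le 2PQ).
\end{equation}
This set is invariant under translation by $1/q$.

When $\bet\in\grB$, Dirichlet's theorem gives a reduced fraction $a/k$ with $|\bet-a/k|\le k^{-2}$ and $P^{7/5}<k\le P^{8/5}$. The number of $h\le 12PQ^2$ with $\|h\bet\|\le Q^2P^{-2}\log P$ is therefore
\[
\ll (PQ^2/k+1)(kQ^2P^{-2}\log P+1)\ll P^{1/5}\log P.
\]
Each such $h$ is divisible by $O(1)$ of the primes $q$. Hence $\bet\in\grG_q$ for at least half of these primes.

Let $F_c(\bet)$ be the sum of $e(\bet x^3)$ over $1\le x\le P$ with $x\equiv c\pmod q$, and put $F=F_1+\dots+F_{q-1}$. Since $|F_0|\le P^{0.7}$, we have $P|f|\ll|F|$ on $\grB$. A residue modulo $q$ has at most three cube roots, so by orthogonality and H\"older's inequality,
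\[
\frac1q\sum_{a=1}^q|F(\bet+a/q)|^{12}\le\frac1q\Bigl(3q\sum_{c=1}^{q-1}|F_c(\bet)|^2\Bigr)^6\ll Q^{10}\sum_{c=1}^{q-1}|F_c(\bet)|^{12}.
\]
For $\bfxi\in\dbT^3$, let $G(\bfxi)$ be the maximum of $|\sum_{y\in I}e(\xi_1y+\xi_2y^2+\xi_3y^3)|$ over the intervals $I\subseteq[1,Y]$. There are $\gg P/Q$ integers $t\in(-P,0]$ with $t\equiv c\pmod q$. For each of them, the substitution $x=t+qy$ shows that $|F_c(\bet)|\le G(\bfxi(\bet,q,t))$, where
\[
\bfxi(\bet,q,t)=(3\bet qt^2,\,3\bet q^2t,\,\bet q^3).
\]
On averaging over $t$ and $q$, and using the invariance of $\grG_q$, we obtain
\begin{equation}\label{3.2}
P^{12}\int_\grB|f|^{12}\d\bet\ll Q^{10}P^{\eps-1}\sum_q\sum_{\substack{-P<t\le0\\ q\nmid t}}\int_{\grG_q}G(\bfxi(\bet,q,t))^{12}\d\bet .
\end{equation}

Call $\bfxi$ and $\bfxi'$ {\it close} when $\|\xi_i-\xi_i'\|\le Y^{-i}$ for $i=1,2,3$. In this case $G(\bfxi)\ll G(\bfxi')$, by partial summation. We claim that for a given $\bfxi\in\dbT^3$, at most one pair $(q,t)$ in \eqref{3.2} admits a point $\bet\in\grG_q$ with $\bfxi(\bet,q,t)$ close to $\bfxi$, and that these points $\bet$ have measure $O(QP^{-3})$.

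Suppose that $(\bet,q,t)$ and $(\bet',q',t')$ are two such triples, and put $n=q't-qt'$ and $\phi=3\bet qn$. The linear forms $q'\xi_2-3t'\xi_3$ and $q'\xi_1-t'\xi_2$ vanish at $\bfxi(\bet',q',t')$, and take the values $q\phi$ and $t\phi$ at $\bfxi(\bet,q,t)$. Hence
\[
\|q\phi\|\ll Q^3P^{-2},\qquad \|t\phi\|\ll Q^2P^{-1}.
\]
The first bound gives $\phi=m/q+O(Q^2P^{-2})$ for some integer $m$, and the second then gives $\|tm/q\|\ll Q^2/P$. As $Q^3=o(P)$ and $q\nmid t$, we have $q\mid m$. Thus $\|\phi\|\ll Q^2P^{-2}$, and \eqref{3.1} forces $n=0$. Since $q\nmid t$, it follows that $q=q'$ and $t=t'$.

Next, the third coordinates show that $\bet-\bet'=m/q^3+O(P^{-3})$ for some integer $m$. The second coordinates give $\|3tm/q\|\ll Q^2P^{-2}$, so $m=qm'$. The first coordinates give $\|3t^2m'/q\|\ll Q/P$, so $q\mid m'$. Therefore $\bet-\bet'$ lies within $O(P^{-3})$ of a multiple of $1/q$, and the claim follows.

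We now bound $G^{12}$ in \eqref{3.2} by its average over the close points. By the claim, the double sum of integrals is
\[
\ll Y^6\cdot QP^{-3}\int_{\dbT^3}G(\bfxi)^{12}\d\bfxi .
\]
The cubic case of Vinogradov's mean value theorem \cite{Woo2016} states that the sum over the full interval $[1,Y]$ has twelfth moment $O(Y^{6+\eps})$ on $\dbT^3$. Completion of the sum in the variable $\xi_1$ extends this bound to $G$. So the right hand side of \eqref{3.2} is $O(Q^{11}P^{\eps-4}Y^{12})=O(P^{8+\eps}/Q)$, as required.
\end{proof}

\begin{lemma}\label{lemma3.2}
One has $\int_\grE w(\bet)\d\bet\ll P^{\eps-1.775}$.
\end{lemma}

\begin{proof}
On $\grE$ we have $w\ll|f|^2\le P^{2.525}|f|^{12}$, so Lemma \ref{lemma3.1} deals with the points outside $\grM(P^{7/5})$. At the other points of $\grE$ the error in \eqref{2.4} is $o(|f|)$. Hence $|f|\ll(q+q|\xi|)^{-1/3}$ and $q+q|\xi|\ll P^{0.7575}$. The measure of $\grM(X)$ is $O(X^2P^{-3})$, so by dyadic summation these points contribute $O((P^{0.7575})^{4/3}P^{-3})=O(P^{-1.99})$.
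\end{proof}

\section{Doubly positive measures}
We call a finite positive measure $\nu$ on a torus {\it doubly positive} when all its Fourier coefficients are real and non-negative, and we write $\nu(\psi)=\int\psi\d\nu$. The property is preserved when $\nu$ is pushed forward by an integral linear form. It is also preserved when $\nu$ is multiplied by a non-negative trigonometric polynomial with non-negative coefficients. Two such polynomials are $w$ and the Fej\'er kernel
\[
K(\bet)=\Bigl|H^{-1}\sum_{h=1}^He(h\bet)\Bigr|^2,\qquad H=4P^3 .
\]
We have $0\le K\le1$ and $\int K=1/H$, and the $h$-th coefficient of $K$ is at least $1/(2H)$ when $|h|\le 2P^3$. Hence a doubly positive measure $\nu$ on $\dbT$ satisfies
\begin{equation}\label{4.1}
\sum_{|h|\le 2P^3}\widehat\nu(h)\le 2H\nu(K).
\end{equation}

Write $\partial_d(y)=(y+d)^3-y^3$. Whenever $\partial_d(y)$ occurs, it is understood that $d\ne0$ and that $y$ and $y+d$ lie in $[1,P]$. We have
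\[
\partial_d(y)-\partial_d(y')=3d(y-y')(y+y'+d),
\]
which is non-zero for $y\ne y'$. By the divisor bound, each integer $h$ therefore satisfies
\begin{equation}\label{4.2}
\#\{(d,y,y'):y\ne y',\ \partial_d(y)-\partial_d(y')=h\}\ll P^\eps .
\end{equation}
The first two bounds of the next lemma are the ones that drive the inductions in \cite{BW2002, BW2016}.

\begin{lemma}\label{lemma4.1}
Let $\nu$ be doubly positive on $\dbT$. Then
\begin{align}
\nu(w)&\ll P^{-1}\nu(1)+P^{1+\eps}\nu(K),\label{4.3}\\
\nu(w^2)&\ll P^{-1}\nu(1)+P^{\eps}\nu(K),\label{4.4}\\
\nu(w)\nu(w^2)&\ll P^\eps\nu(1)\nu(K).\label{4.5}
\end{align}
\end{lemma}

\begin{proof}
The coefficients of $D$ are $O(P^{\eps-2})$ by the divisor bound, so \eqref{4.3} follows from \eqref{4.1}. By Cauchy's inequality,
\[
w(\bet)^2\ll P^{-2}+P^{-3}\sum_d\Bigl|\sum_ye(\bet\partial_d(y))\Bigr|^2 .
\]
The right hand side has constant term $O(P^{-1})$, and by \eqref{4.2} its other coefficients are $O(P^{\eps-3})$. This proves \eqref{4.4}. By \eqref{2.2}, all coefficients of $w^2$ are $O(P^{\eps-2})$, whence also
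\begin{equation}\label{4.6}
\nu(w^2)\ll P^{1+\eps}\nu(K).
\end{equation}
For \eqref{4.5} we may suppose that $\nu(1)=1$. If $\nu(K)\ge P^{-1}$, we use \eqref{4.4} and $\nu(w)\le2$. If $P^{-2}\le\nu(K)<P^{-1}$, we use \eqref{4.3} and \eqref{4.4}. If $\nu(K)<P^{-2}$, we use \eqref{4.3} and \eqref{4.6}.
\end{proof}

When $\nu(1)=1$, the bounds \eqref{4.3} and \eqref{4.4} give $\nu(w)\ll P^{-1}+P^\eps\nu(K)^{1/3}$. The exponent $1/3$ corresponds to the square-root barrier, and we must increase it. The obstacle lies at $\nu(K)=P^{-3/2}$. To remove it we use an $\ell^p$-improving estimate, proved by the method of refinements (compare \cite{Chr1998, DHV2022}).

\begin{lemma}\label{lemma4.2}
Let $A(\bet)=\sum_na_ne(n\bet)$ be a trigonometric polynomial with $a_n\ge0$. Then
\[
\int_\dbT w|A|^2\d\bet\ll P^{-1}\|a\|_2^2+P^{\eps-3/2}\|a\|_2\|a\|_1 .
\]
\end{lemma}

\begin{proof}
Let $B(n,d)$ be the sum of $a_{n+\partial_d(y)}$ over those $y$ for which $a_{n+\partial_d(y)}\le a_n$, and put $\Sigma=\sum_{n,d}a_nB(n,d)$. By symmetry, the integral is at most $2P^{-1}\|a\|_2^2+2P^{-2}\Sigma$. When we expand $\sum_{n,d}B(n,d)^2$, the terms with $y=y'$ contribute at most $\Sigma$, and by \eqref{4.2} the others contribute $O(P^\eps\|a\|_1^2)$. Cauchy's inequality now gives
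\[
\Sigma^2\ll P\|a\|_2^2\bigl(\Sigma+P^\eps\|a\|_1^2\bigr),
\]
and so $\Sigma\ll P\|a\|_2^2+P^{1/2+\eps}\|a\|_2\|a\|_1$.
\end{proof}

\begin{lemma}\label{lemma4.3}
Put $\tet=100/299$. Then every doubly positive measure $\nu$ on $\dbT$ satisfies
\[
\nu(w)\ll P^{-1}\nu(1)+P^\eps\nu(1)^{1-\tet}\nu(K)^\tet .
\]
\end{lemma}

\begin{proof}
We may suppose that $\nu(1)=1$, and we write $\nu(K)=P^{-\rho}$. If $\rho\le1.49$, then $\tet\rho<1/2$, and the result follows from \eqref{4.4} and the inequality $\nu(w)^2\le\nu(w^2)$. If $\rho\ge1.505$, then $\rho-1\ge\tet\rho$, and the result follows from \eqref{4.3}. In the remaining range we have $\tet\rho<0.505$. It therefore suffices to prove that $\nu(w)\ll P^{\eps-0.505}$ when $\rho\ge1.49$.

Let $A=H(\nu*K)$. This is a non-negative polynomial of integral $1$, with coefficients $a_n=(1-|n|/H)_+\widehat\nu(n)\in[0,1]$. Thus
\[
\|a\|_2^2\le\|a\|_1=H\nu(K)\ll P^{1.51},
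\]
and Lemma \ref{lemma4.2} gives $\int wA^2\ll P^{0.765+\eps}$. On comparing Fourier coefficients, we see that $\nu(w)\le2\int wA$. Outside $\grE$ we have $w\ll P^{-0.505}$. Hence, by Schwarz's inequality and Lemma \ref{lemma3.2},
\[
\nu(w)\ll P^{-0.505}+\Bigl(\int_\grE w\d\bet\Bigr)^{1/2}\Bigl(\int_\dbT wA^2\d\bet\Bigr)^{1/2}\ll P^{\eps-0.505}.\qedhere
\]
\end{proof}

\section{A mean value at the barrier}
In this section $I$ and $J$ are disjoint sets of column indices with $|I|<r$, and we write $K_I=\prod_{j\in I}K(\gam_j)$. The factor $K_I$ has the effect of removing $|I|$ of the equations. Closely related mean values are treated in \cite{BW2002, BW2016, BW2016b}. We can afford a weaker estimate, which has a short proof. The comparison with a random set of columns resembles that of Samorodnitsky \cite{Sam2020}.

\begin{lemma}\label{lemma5.1}
If $|J|=2(r-|I|)$, then
\[
\oint K_I\prod_{j\in J}w_j^{3/2}\d\bfalp\ll P^{2\sqrt r-3r}.
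\]
\end{lemma}

\begin{proof}
For arbitrary disjoint $I'$ and $J'$, let $E(I',J')$ be the mean, over $\bfe\in\{1,2\}^{J'}$, of
\[
\log\oint K_{I'}\prod_{j\in J'}w_j^{e_j}\d\bfalp .
\]
By H\"older's inequality, the integral in the lemma is at most $\exp E(I,J)$.

Suppose that $k\notin I'\cup J'$. For each $\bfe$, the measure $K_{I'}\prod_{j\in J'}w_j^{e_j}\d\bfalp$ is doubly positive. We apply \eqref{4.5} to its image under $\gam_k$, take logarithms, and average over $\bfe$. This gives
\[
E(I',J'\cup\{k\})\le\tfrac12E(I',J')+\tfrac12E(I'\cup\{k\},J')+\eps\log P+O(1).
\]
By iteration, $E(I,J)\le\dbE\,E(I\cup S,\emptyset)+\eps\log P+O(1)$, where $S$ is a uniformly random subset of $J$. Any $r$ of the forms are independent, so $E(I',\emptyset)\le-3\min\{|I'|,r\}\log P$. The random variable $|I\cup S|$ has mean $r$ and variance at most $r/2$. Hence $\dbE(r-|I\cup S|)_+\le\frac12\sqrt r$, and the lemma follows.
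\end{proof}

The next lemma shows that a set can make a significant contribution only if the levels $z_j$ on it are nearly equal.

\begin{lemma}\label{lemma5.2}
Suppose that $|J|\ge2(r-|I|)$ and $\lam\in\{\frac12,1\}$, and put $\Delta=3(r-|I|)-\lam|J|$. Let $\grB\subseteq\dbT^r$ be measurable, and suppose that
\[
\Delta z-\frac12\sum_{j\in J}|z_j-z|\le\Omega
\]
for all $\bfalp\in\grB$ and $z\in[0,1]$. Then
\[
\int_\grB K_I\prod_{j\in J}w_j^\lam\d\bfalp\ll P^{\Omega+2\sqrt r-3r}.
\]
\end{lemma}

\begin{proof}
Given $\bfalp\in\grB$, let $J'\subseteq J$ index the $2(r-|I|)$ smallest levels, and let $z$ be the largest of these. Then
\[
\lam\sum_{j\in J}z_j=\frac32\sum_{j\in J'}z_j-\Delta z+\Bigl(\frac32-\lam\Bigr)\sum_{j\in J'}(z-z_j)+\lam\sum_{j\in J\setminus J'}(z_j-z)\ge\frac32\sum_{j\in J'}z_j-\Omega .
\]
By \eqref{2.1}, we therefore have $\prod_Jw_j^\lam\ll P^\Omega\prod_{J'}w_j^{3/2}$. Now sum over the possible sets $J'$ and apply Lemma \ref{lemma5.1}.
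\end{proof}

\section{Cancellation by complification}
For a bounded measurable function $\Phi$ on $\dbT^l$ and $m\ge1$, define
\begin{equation}\label{6.1}
\|\Phi\|_{(m)}=\sup\Bigl|\int_{(\dbT^l)^m}\Phi(\bfu_1+\dots+\bfu_m)\,\psi_1\cdots\psi_m\d\bfu_1\cdots\d\bfu_m\Bigr| .
\end{equation}
The supremum is over measurable functions $\psi_i(\bfu_1,\ldots,\bfu_m)$, bounded by $1$, such that $\psi_i$ does not depend on $\bfu_i$. This is the discrepancy over cylinder intersections of \cite{BNS1992}. It is a seminorm, invariant under translations and under changes of sign of the coordinates, and $\|\Phi\|_{(1)}=|\int\Phi|$. If $\Phi$ depends on only some of the coordinates, then on fixing the others we see that $\|\Phi\|_{(m)}$ is at most the corresponding quantity on the smaller torus.

We begin with a form of the generalised von Neumann inequality.

\begin{lemma}\label{lemma6.1}
Let $J_0$ and $J_1$ be disjoint sets of column indices with $|J_0|=\lfloor r/2\rfloor$ and $|J_1|\le6r$. Let $\Phi$ be a bounded measurable function on $\dbT^{J_0}$, and let $\phi_j$ $(j\in J_1)$ be bounded measurable functions on $\dbT$. Then for every $\bfh\in\dbZ^r$ one has
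\[
\Bigl|\oint\Phi\bigl((\gam_j)_{j\in J_0}\bigr)\prod_{j\in J_1}\phi_j(\gam_j)\,e(\bfh\cdot\bfalp)\d\bfalp\Bigr|\le\|\Phi\|_{(12)}\prod_{j\in J_1}\sup|\phi_j| .
\]
\end{lemma}

\begin{proof}
Partition $J_1$ into sets $S_1,\ldots,S_{12}$, each of size at most $\lceil r/2\rceil$. The forms indexed by $J_0\cup S_i$ are linearly independent. So there are linear maps $L_i:\dbR^{J_0}\to\dbR^r$ such that $\gam_j(L_i\bfu)$ equals $u_j$ for $j\in J_0$, and vanishes for $j\in S_i$. Replace $\bfalp$ by $\bfalp+\sum_iL_i\bfu_i$, and average over $\bfu_i\in[0,1)^{J_0}$.

For fixed $\bfalp$, the first factor becomes a translate of $\Phi(\bfu_1+\dots+\bfu_{12})$, and the product over $S_i$ does not depend on $\bfu_i$. The factor $e(\bfh\cdot L_i\bfu_i)$ may be absorbed into the product over any other set $S_{i'}$. The lemma now follows from \eqref{6.1}.
\end{proof}

Next we construct a majorant for the cubes, modelled on the square sieve \cite{HB1984}.

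\begin{lemma}\label{lemma6.2}
Let $0<\kappa\le1/6$ be fixed, and put $V=P^\kappa$. There is a function $\Lambda(n)=\sum_t\lam_te(tn)\ge0$ on $\dbZ$, where $t$ runs over a finite subset of $\dbT$ and $\sum_t|\lam_t|\le2V$, such that $\Lambda(-x^3)\ge\frac12$ for $1\le x\le P$, and
\begin{equation}\label{6.2}
\sum_{1\le y\le P}\Lambda(h-y^3)\ll P^{1+\eps}V^{-1}\quad (0<|h|\le2P^3).
\end{equation}
\end{lemma}

\begin{proof}
There are $W\gg V/\log V$ primes $p\equiv1\pmod3$ in $(V,2V]$. For each of them choose a character $\chi_p$ of order $3$, and put $\Lambda(n)=|W^{-1}\sum_p\chi_p(n)|^2$. The expansion of $\chi_p$ in additive characters has coefficients of modulus $p^{-1/2}$, which gives the bound for $\sum|\lam_t|$. We have $\chi_p(-x^3)=1$ unless $p\mid x$, and this happens for $O(1)$ of the primes. So $\Lambda(-x^3)\ge\frac12$.

Now expand the square in \eqref{6.2}. There are $O(W)$ pairs $p,p'$ with $p=p'$ or $(pp',h)>1$, and they contribute $O(P/W)$. When $p\nmid h$, the standard evaluation of Jacobi sums gives
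\[
\sum_{y\bmod p}\chi_p(h-y^3)=\sum_{u\bmod p}\chi_p(h-u)\bigl(1+\chi_p(u)+\overline\chi_p(u)\bigr)\ll p^{1/2}.
\]
For each remaining pair, the sum over $1\le y\le P$ is therefore $O(P/V+V^2)$. This proves \eqref{6.2}.
\end{proof}

Let $\calD$ be the class of polynomials
\[
P^{-2}\sum_{\substack{1\le x,y\le P\\ x\ne y}}a_xb_y\,e(\bet(x^3-y^3))\qquad (|a_x|,|b_y|\le1).
\]
By \eqref{2.2}, the members of $\calD$ have $L^2$-norm $O(P^{\eps-1})$. We now show that they are smaller than this in each of the seminorms \eqref{6.1}. Put $\del_m=25^{1-m}$.

\begin{lemma}\label{lemma6.3}
If $\Phi(\bfu)=\Phi_1(u_1)\cdots\Phi_l(u_l)$ with each $\Phi_j\in\calD$, then
\[
\|\Phi\|_{(m)}\ll P^{-l(1+\del_m)}.
\]
\end{lemma}

\begin{proof}
The case $l=0$ is trivial, so let $l\ge1$. We use induction on $m$. When $m=1$, the left hand side vanishes. Suppose then that $m\ge2$, and apply Lemma \ref{lemma6.2} with $V=P^{\del_{m-1}/6}$.

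Let $a_x$ and $b_y$ be the weights defining $\Phi_j$, and put
\[
A_j(\bet)=P^{-1}\sum_xa_xe(\bet x^3),\qquad B_j(\bet)=P^{-1}\sum_yb_ye(-\bet y^3).
\]
Write $A(\bfu)=\prod_jA_j(u_j)$ and $B(\bfu)=\prod_jB_j(u_j)$. On subtracting $1$ from a de la Vall\'ee Poussin kernel, we obtain an even polynomial $k$ with $\int|k|\le4$, such that $\widehat k(h)=1$ for $0<|h|\le P^3$, while $\widehat k(h)=0$ for $h=0$ and for $|h|>2P^3$. Let $\Pi$ denote convolution with $k(u_1)\cdots k(u_l)$. Then $\Phi=\Pi(AB)$.

Take functions $\psi_i$ as in \eqref{6.1}, and write $\bfu=\bfu_1$, $\bfu'=(\bfu_2,\ldots,\bfu_m)$ and $\bfsig=\bfu_2+\dots+\bfu_m$. For fixed $\bfu'$, regard $\psi_2\cdots\psi_m$ as a function of $\bfu$, and put $\Theta=\Pi(\psi_2\cdots\psi_m)$. Then $|\Theta|\le4^l$. The square of the modulus of the integral in \eqref{6.1} is at most $\int|\calI(\bfu')|^2\d\bfu'$, where
\[
\calI(\bfu')=\int A(\bfu+\bfsig)Z(\bfu)\d\bfu,\qquad Z(\bfu)=B(\bfu+\bfsig)\Theta(\bfu).
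\]
Put $\lam_\bft=\lam_{t_1}\cdots\lam_{t_l}$. By Cauchy's inequality, Lemma \ref{lemma6.2} and Parseval's identity,
\begin{align*}
|\calI(\bfu')|^2&\le P^{-l}\sum_\bfx|\widehat Z(-x_1^3,\ldots,-x_l^3)|^2\ll P^{-l}\sum_{\bfh\in\dbZ^l}\Lambda(h_1)\cdots\Lambda(h_l)|\widehat Z(\bfh)|^2\\
&=P^{-l}\sum_\bft\lam_\bft\int Z(\bfu+\bft)\overline{Z(\bfu)}\d\bfu .
\end{align*}
Separating the diagonal terms, we write
\[
B_j(\bet+t)\overline{B_j(\bet)}=\omega_j(t)+\Phi_{j,t}(\bet),\qquad \omega_j(t)=P^{-2}\sum_y|b_y|^2e(-ty^3),
\]
where $\Phi_{j,t}\in\calD$. It follows that
\begin{equation}\label{6.3}
\int|\calI(\bfu')|^2\d\bfu'\ll P^{-l}\sum_{S\subseteq\{1,\ldots,l\}}|T_S|,
\end{equation}
where
\[
T_S=\sum_\bft\lam_\bft\prod_{j\notin S}\omega_j(t_j)\iint\prod_{j\in S}\Phi_{j,t_j}(u_j+\sigma_j)\,\Theta(\bfu+\bft)\overline{\Theta(\bfu)}\d\bfu\d\bfu' .
\]

Suppose first that $|S|>l/4$. Fix $\bft$ and $\bfu$, and open the two convolutions defining $\Theta$. For fixed values of the convolution variables, we obtain a product of $m-1$ functions of $\bfu'$, bounded by $1$, which omit the variables $\bfu_2,\ldots,\bfu_m$ in turn. By the inductive hypothesis, the integral over $\bfu'$ is $O(P^{-|S|(1+\del_{m-1})})$. Since $|\omega_j|\le P^{-1}$, we obtain
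\[
T_S\ll V^lP^{-l-\del_{m-1}|S|}\le P^{-l}V^{-l/2}.
\]

Suppose next that $|S|\le l/4$. Fix $\bfu'$ and the $t_j$ with $j\in S$, and sum over the other $t_j$ inside the integral. This multiplies the $\bfh$-th Fourier coefficient of a translate of $\Theta$ by
\[
\prod_{j\notin S}\sum_t\lam_t\omega_j(t)e(th_j)=\prod_{j\notin S}P^{-2}\sum_y|b_y|^2\Lambda(h_j-y^3).
\]
On the support of $\widehat\Theta$ we have $0<|h_j|\le2P^3$ for all $j$. So by \eqref{6.2}, the resulting function has $L^2$-norm $O(P^\eps(PV)^{|S|-l})$. The factor $\overline{\Theta(\bfu)}$ is bounded, and the product over $S$ has $L^2$-norm $O(P^{\eps-|S|})$. We apply Schwarz's inequality and sum over the remaining $t_j$, to find that
\[
T_S\ll P^{\eps-l}V^{2|S|-l}\le P^{\eps-l}V^{-l/2}.
\]

By \eqref{6.3}, we conclude that $\|\Phi\|_{(m)}\ll P^{\eps-l}V^{-l/4}=P^{\eps-l(1+\del_{m-1}/24)}$. This completes the induction.
\end{proof}

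From now on we write $\del=\del_{12}$, and note that $\del>400\eta$.

\begin{lemma}\label{lemma6.4}
If $\Phi(\bfu)=g(u_1)\cdots g(u_l)$, then $\|\Phi\|_{(12)}\ll P^{-l(1/2+\del)}$.
\end{lemma}

\begin{proof}
Since $(2P+1)g=1+Pf+P\overline f$, it suffices to prove the bound, for all $l$, with $f$ in place of $g$. In that case, an application of Schwarz's inequality in \eqref{6.1} removes $\psi_1$ and gives
\[
\|\Phi\|_{(12)}^2\le\int_{\dbT^l}\bigl\|\Phi(\,\cdot+\bft)\overline\Phi\bigr\|_{(11)}\d\bft .
\]
As a function of $\bet$, the product $f(\bet+t)\overline{f(\bet)}$ is the sum of the constant $P^{-1}f(t)$ and a member of $\calD$. We expand the product over the $l$ coordinates, and use Lemma \ref{lemma6.3} and the bound $\int|f|\le P^{-1/2}$. The right hand side is then $O((P^{-3/2}+P^{-1-\del_{11}})^l)$, which suffices because $\del_{11}\ge2\del$.
\end{proof}

\section{Large values below the barrier}
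Fix a set $\calJ$ of $\lceil(3-\tau)r\rceil$ column indices. Our aim in this section is to bound the integral of $\prod_{j\in\calJ}w_j$ over the set $\grL$ on which $z_j\le1-\eta$ for every $j\in\calJ$.

Put $l=\lfloor r/2\rfloor$ and $b=\lfloor\eta^2r/8\rfloor$. Since $\eta b\ge\tau r+1$, we may choose disjoint subsets $J_0$, $J_1$, $J_2$ of $\calJ$ with
\[
|J_0|=l,\qquad |J_0|+|J_1|=3r-b,\qquad |J_2|=\lceil(1-\eta)b\rceil .
\]
Define
\begin{equation}\label{7.1}
\Psi(\bfalp)=\Biggl(\sum_{\substack{S\subseteq J_0\\ |S|\ge l/2}}(2/P)^{l-|S|}\prod_{j\in S}D_j\Biggr)\prod_{j\in J_1}w_j .
\end{equation}
If all subsets $S$ were admitted, the sum would be $\prod_{j\in J_0}w_j$. We have thus deleted the terms in which most of the pairs of variables in $J_0$ are diagonal. The polynomial $\Psi$ is real and even, and its coefficients are non-negative.

We divide $\dbT^r$ into three even sets. Let $\grt$ be the set on which at most $\eta r$ indices $j\in J_1$ have $z_j\le1-\eta$. Let $\gru$ be the part of $\dbT^r\setminus\grt$ on which at most $l/2$ indices $j\in J_0$ have $z_j\le1-\eta/2$, and let $\grv$ be the remaining set. Note that $\grL\subseteq\grv$.

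\begin{lemma}\label{lemma7.1}
On $\grv$ one has $\Psi=(1+O(P^{-\eta/2}))\prod_{j\in J_0\cup J_1}w_j$. Moreover, there is a constant $C_0>0$ such that the sum $\mu$ of the measure $\Psi1_\grv\d\bfalp$ and a point mass $C_0P^{-3r}$ at the origin is doubly positive.
\end{lemma}

\begin{proof}
Let $\bfalp\in\grv$. Each set $S\subseteq J_0$ with $|S|<l/2$ omits an index $j$ with $w_j\gg P^{\eta/2-1}$. By \eqref{2.1}, the corresponding term is $O(P^{-\eta/2}\prod_{J_0}w_j)$. This proves the first assertion, and shows that $\mu$ is a positive measure. The coefficients of $\Psi$ are non-negative, so it remains to prove that
\begin{equation}\label{7.2}
\int_{\grt\cup\gru}\Psi(\bfalp)e(\bfh\cdot\bfalp)\d\bfalp\ll P^{-3r},
\end{equation}
uniformly for $\bfh\in\dbZ^r$.

We split $\grt$ according to the set of $j\in J_1$ with $z_j\le1-\eta$. This expresses $1_\grt\prod_{J_1}w_j$ as a sum of $O(1)$ products $\prod_{J_1}\phi_j(\gam_j)$, for each of which
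\[
\prod_{j\in J_1}\sup|\phi_j|\ll P^{-(1-\eta)(|J_1|-\eta r)}\le P^{-|J_1|+4\eta r}.
\]
By Lemma \ref{lemma6.3}, the sum over $S$ in \eqref{7.1} has seminorm $\|\cdot\|_{(12)}$ of size $O(P^{-l-\del l/2})$, and here $\del l/2\ge60\eta r$. Lemma \ref{lemma6.1} now shows that the integral over $\grt$ is $O(P^{-3r+b-56\eta r})$, which is acceptable.

On $\gru$, at least $\eta r$ of the levels indexed by $J_0\cup J_1$ are at most $1-\eta$, and at least $\eta r$ of them exceed $1-\eta/2$. Hence $\sum_j|z_j-z|\ge\eta^2r/2$ for every $z$. We have $\Psi\ll\prod_{J_0\cup J_1}w_j$, so we may apply Lemma \ref{lemma5.2} with $I=\emptyset$, $\lam=1$, $\Delta=b$ and $\Omega=b-\eta^2r/4$. Since $\Omega\le-2\sqrt r$, this completes the proof of \eqref{7.2}.
\end{proof}

We now bring in the columns of $J_2$ one at a time, by means of Lemma \ref{lemma4.3}.

\begin{lemma}\label{lemma7.2}
One has
\[
\int_\grL\prod_{j\in\calJ}w_j\d\bfalp\ll P^{3\sqrt r-3r}.
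\]
\end{lemma}

\begin{proof}
For disjoint subsets $I$ and $J$ of $J_2$, put
\[
M(I,J)=P^{3r}\int K_I\prod_{j\in J}w_j\d\mu .
\]
We first estimate $M(I,\emptyset)$, by Lemma \ref{lemma5.2} with the columns $J_0\cup J_1$, and with $\lam=1$ and $\Delta=b-3|I|$. On $\grv$, at least $\eta r$ levels are at most $1-\eta$, and we have $\Delta\le\eta r/2$. Hence, for $z\in[0,1]$,
\[
\Delta z-\frac12\sum_j|z_j-z|\le\Delta z-\frac{\eta r}2(z-1+\eta)_+\le(1-\eta)\Delta_+ .
\]
The point mass contributes $O(1)$, and so
\begin{equation}\label{7.3}
M(I,\emptyset)\ll P^{(1-\eta)(b-3|I|)_++2\sqrt r}.
\end{equation}
Next, let $k\in J_2\setminus(I\cup J)$. By Lemma \ref{lemma7.1}, the image of $K_I\prod_Jw_j\d\mu$ under $\gam_k$ is doubly positive. Lemma \ref{lemma4.3} therefore gives
\begin{equation}\label{7.4}
M(I,J\cup\{k\})\ll P^{-1}M(I,J)+P^\eps M(I,J)^{1-\tet}M(I\cup\{k\},J)^\tet .
\end{equation}

To solve this recursion, put $U(x)=3000\log(1+\exp(x/3000))$. Then $U(x)\ge x_+$, the derivative $U'$ is increasing with values in $(0,1)$, and $U'(x-3)\ge\exp(-1/1000)U'(x)$. Since $3\tet=300/299$, we have $3\tet(1-\eta)\exp(-1/1000)>1$. It follows that
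\[
U(x)-U(x-1)\le U'(x)\le\tet\bigl(U(x)-U(x-3(1-\eta))\bigr),
\]
and hence
\begin{equation}\label{7.5}
\max\bigl\{U(x)-1,\ (1-\tet)U(x)+\tet U(x-3(1-\eta))\bigr\}\le U(x-1).
\end{equation}
We claim that
\[
M(I,J)\ll P^{U(x)+2\sqrt r+\eps},\qquad\text{where}\quad x=(1-\eta)(b-3|I|)-|J| .
\]
When $J$ is empty, this follows from \eqref{7.3}. The inequalities \eqref{7.4} and \eqref{7.5} supply the inductive step from $J$ to $J\cup\{k\}$.

Now take $I=\emptyset$ and $J=J_2$. Then $x\le0$, so $U(x)<3000$ and $M(\emptyset,J_2)\ll P^{3\sqrt r}$. Since $\grL\subseteq\grv$ and $w\le2$, the result follows from the first assertion of Lemma \ref{lemma7.1}.
\end{proof}

\section{The minor arcs}
It remains to prove \eqref{2.8}. Put $l=\lfloor r/2\rfloor$ as before, and now take $J_0=\{1,\ldots,l\}$ and $J_1=\{l+1,\ldots,s_0\}$. Let $\grt'$ be the set of $\bfalp$ for which at most $\eta r$ indices $j\in J_1$ have $z_j\le1-2\eta$.

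\begin{lemma}\label{lemma8.1}
One has $\int_{\grn\cap\grt'}g_1\cdots g_s\d\bfalp\ll P^{-3r-1}$.
\end{lemma}

\begin{proof}
As in the proof of Lemma \ref{lemma7.1}, the function $1_{\grt'}\prod_{J_1}g_j$ is a sum of $O(1)$ products $\prod_{J_1}\phi_j(\gam_j)$. By \eqref{2.1}, each of these satisfies
\begin{equation}\label{8.1}
\prod_{j\in J_1}\sup|\phi_j|\ll P^{-|J_1|/2+7\eta r}.
\end{equation}
The product of the $g_j$ with $j>s_0$ is an average of characters $e(\bfh\cdot\bfalp)$. Lemmas \ref{lemma6.1} and \ref{lemma6.4} therefore give
\[
\int_{\grt'}g_1\cdots g_s\d\bfalp\ll P^{-s_0/2+7\eta r-\del l}\ll P^{-3r-1},
\]
because $s_0/2\ge3r-\tau r/2$ and $\del l\ge120\eta r$.

Outside $\grn$, at least $r$ of the forms $\gam_j$ lie in $\grM(P)$, which has measure $O(P^{-1})$. So $\grt'\setminus\grn$ has measure $O(P^{-r})$. By \eqref{8.1}, the integrand on this set is $O(P^{-5r/2})$. We may thus remove it from $\grt'$ at an acceptable cost.
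\end{proof}

\begin{lemma}\label{lemma8.2}
One has $\int_{\grn\setminus\grt'}|g_1\cdots g_s|\d\bfalp\ll P^{-3r-1}$.
\end{lemma}

\begin{proof}
We bound $|g_j|$ by $1$ for $j>s_0$, and consider only the indices $j\le s_0$. Put $n=\lceil(3-\tau)r\rceil$, so that $s_0-2n\ge\tau r-2$.

Consider first the points of $\grn\setminus\grt'$ at which fewer than $n$ levels are at most $1-\eta$. Here at least $\eta r$ levels exceed $1-\eta$, and at least $\eta r$ levels are at most $1-2\eta$. Hence $\sum_j|z_j-z|\ge\eta^2r$ for every $z$. We apply Lemma \ref{lemma5.2} with $I=\emptyset$, $\lam=\frac12$ and $\Delta=3r-s_0/2\le\tau r/2$. We may take $\Omega=(\tau-\eta^2)r/2\le-2\sqrt r-1$, so these points contribute $O(P^{-3r-1})$.

At each remaining point, let $\calJ$ index the $n$ smallest levels. All of these are at most $1-\eta$. Since $\bfalp\in\grn$, more than $s_0-5r\ge s_0-2n$ of the forms lie outside $\grM(P)$. By \eqref{2.5}, the $s_0-2n$ largest levels are therefore at least $\frac12-\eps$. The $2n$ smallest levels have sum at least $2\sum_{j\in\calJ}z_j$, and so
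\[
|g_1\cdots g_{s_0}|\ll P^{\eps-(\tau r-2)/4}\prod_{j\in\calJ}w_j .
\]
We sum over the possible sets $\calJ$ and apply Lemma \ref{lemma7.2}. The contribution of these points is
\[
\ll P^{-3r+3\sqrt r-(\tau r-2)/4+\eps},
\]
and this is $O(P^{-3r-1})$ because $\tau=10^{-55}$ and $r\ge10^{120}$.
\end{proof}

Lemmas \ref{lemma8.1} and \ref{lemma8.2} together establish \eqref{2.8}. As explained at the end of \S2, this completes the proof of Theorem \ref{theorem1.1}.

\end{document}
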